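\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Span}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mapping class groups and alternating groups]
{The group induced by the mapping class group on the
$\PSL(2,p)$-covers of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

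\begin{abstract}
The mapping class group of a surface of genus $g\ge2$ permutes the
$\PSL(2,p)$-covers of the surface. We show that on every orbit of
redundant covers it induces the alternating or symmetric group, for all
primes $p\ge5$ and with no lower bound on $g$ in terms of $p$. It follows
that mapping class groups of genus at least three are residually
alternating, and that surface groups have infinitely many alternating
groups as characteristic quotients. The proof uses a group of
translations to obtain primitivity, and then the classification of
primitive groups of small minimal degree.
\end{abstract}

\maketitle

\section{Introduction}

In 1977 Gilman~\cite{Gil} studied how the automorphism group of a free
group $F_r$ permutes the normal subgroups with a given finite simple
quotient $G$. For $G=\PSL(2,p)$, $p\ge5$ and $r\ge3$, he found that the
induced group is alternating or symmetric, and he deduced that
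$\Out(F_r)$ is residually alternating. Gilman and Evans~\cite{Eva}
obtained the same conclusion for every nonabelian simple $G$ on one
orbit, that of the generating tuples with a redundant entry.

Dunfield and Thurston~\cite[Section 7]{DT} proved the analogue for the
mapping class group of a closed surface, and used it to count the covers
of a random $3$-manifold. Their theorem needs the genus to be large in
terms of $G$. So does its refinement by Kuperberg and
Samperton~\cite{KS}, and the version for braid groups of Roberts and
Venkatesh~\cite{RV} likewise needs many strands. For a fixed surface these
results do not produce infinitely many alternating quotients, and the
analogue of Gilman's theorem in a fixed genus $g\ge2$ has, to our
knowledge, remained open. What is known in fixed genus comes from quantum
representations and concerns groups of Lie type. Funar~\cite{Fun} and
Masbaum and Reid~\cite{MR} found infinitely many such quotients of the
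mapping class group, and Funar and Lochak~\cite{FL} found infinitely many
as characteristic quotients of surface groups (see~\cite{CLT} for $F_2$).

Aragona, Caranti and Sala~\cite{ACS} met a question of the same kind for
the round functions of a block cipher. Their group contains a regular
group of translations, so a block of imprimitivity has to be a coset of a
subgroup. They rule out the cosets, and a classification of primitive
groups then leaves only the alternating group. Here we carry this method
over to surfaces. If a $G$-cover is trivial along a curve, then sliding the
corresponding handle translates one monodromy element by arbitrary
elements of $G$, much as key addition translates a plaintext. We obtain
the analogue of the Gilman--Evans theorem for $G=\PSL(2,p)$, for every
genus $g\ge2$, any number of punctures and every prime $p\ge5$.

The closest earlier result for a fixed surface is due to Meiri and
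Puder~\cite{MP}. They treat the once-punctured torus with commutator trace
$-2$, that is, the Markoff equation modulo $p$, for a set of primes of
density one. From their paper we borrow the use of elements of order $p$
and of the coprime cycle lengths of a Dehn twist. For recent work on the
orbits in the case of the punctured torus and the four-punctured sphere,
see~\cite{Mar,KN}.

Section~\ref{sec:action} sets up the action. Section~\ref{sec:main}
contains the main theorem and three consequences. Primitivity is proved in
Section~\ref{sec:prim}, and Section~\ref{sec:ons} identifies the primitive
group.

\section{The action on covers}\label{sec:action}

Throughout, $p\ge5$ is a prime and $G=\PSL(2,p)$. This is a simple group,
with $\Aut(G)=\PGL(2,p)$. Traces are those of lifts to $\SL(2,p)$, and an
element of order $p$ is lifted to trace $2$. The following facts are
classical~\cite[II.8]{Hup}.

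\begin{lemma}\label{lem:G}\
\begin{enumerate}
\item The order of any element of $G$ divides one of the pairwise coprime
numbers $p$, $(p-1)/2$, $(p+1)/2$, and each of these is the order of some
element.
\item The order of a nontrivial element is determined by its trace. It is
$p$ exactly when the trace is $\pm2$, and it is $3$ when the trace is
$\pm1$.
\item Two non-commuting elements of order $p$ generate $G$.
\item A proper subgroup of $G$ is metabelian, or isomorphic to $\Sym(4)$ or
$\Alt(5)$.
\end{enumerate}
\end{lemma}

Up to an automorphism, an element of order $p$ is $u=\mat1101$, and
\begin{equation}\label{eq:trace}
\operatorname{tr}(xu^t)=\alpha+\delta+\gamma t
\qquad\text{for } x=\mat\alpha\beta\gamma\delta .
\end{equation}
If $\Span{x,u}=G$, then $\gamma\ne0$, and this is a bijective function of
$t\in\F_p$.

Let $\Sigma$ be a connected oriented surface of genus $g\ge2$ with $n\ge0$
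punctures, let $\pi=\pi_1(\Sigma)$, and let $\Gamma$ be the pure mapping
class group of $\Sigma$. By a \emph{curve} we always mean an isotopy class
of nonseparating simple closed curves. Two curves are \emph{dual} if they
can be made to cross exactly once. The Dehn twist along $c$ is written
$T_c$, so that $\varphi T_c\varphi^{-1}=T_{\varphi(c)}$. We quote the
following from~\cite[Chapters 3--5]{FM}.

\begin{lemma}\label{lem:Gamma}\
\begin{enumerate}
\item The twists along curves generate $\Gamma$, and they are all
conjugate. If $(g,n)=(2,0)$, the twists along a chain of five curves
suffice.
\item Any two curves are joined by a sequence of curves in which
consecutive terms are dual.
\item If $c,d$ are dual, then $T_cT_d(c)=d$.
\item If $g\ge3$, then $\Gamma$ is perfect and has trivial centre.
\end{enumerate}
\end{lemma}

Let $X$ be the set of epimorphisms $\rho:\pi\to G$, taken modulo
$\Aut(G)$. Its elements $[\rho]$ correspond to the regular covers of
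$\Sigma$ with group $G$. The group $\Gamma$ acts on $X$ on the right, by
$[\rho]\varphi=[\rho\circ\varphi_*]$. For a curve $c$ the order of
$\rho(c)$ depends only on $[\rho]$. Since $T_c^k$ changes a loop by
inserting conjugates of $c^{\pm k}$, we have
\begin{equation}\label{eq:fix}
[\rho]T_c^k=[\rho]\qquad\text{whenever }\rho(c)^k=1 .
\end{equation}

A regular neighbourhood of two dual curves $a,b$ is a one-holed torus, the
\emph{handle} $(a,b)$. We put the base point on its boundary and regard
$a,b$ as generators of its fundamental group. Together with the fundamental
group $\pi'$ of the complement, they generate $\pi$. A mapping class
supported in the handle fixes $\pi'$ elementwise. For every $t\in\Z$ the
element $ab^t$ is represented by a curve in the handle.

Cut $\Sigma$ along $a$ and cap the two new boundary circles with discs
$D_1,D_2$. Call the resulting surface $\widehat\Sigma$, and its fundamental
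group $\widehat\pi$. Then
\[
\pi/\Span{\!\Span{a}\!}=\widehat\pi*\Span b ,
\]
where $\widehat\pi$ is the image of $\pi'$. A homomorphism $\rho$ with
$\rho(a)=1$ therefore consists of a homomorphism
$\widehat\rho:\widehat\pi\to G$ and an element $\rho(b)$. For $y\in G$ we
write $\rho_y$ for the homomorphism with the same $\widehat\rho$, and with
$\rho_y(b)=y$.

Consider a compactly supported isotopy of $\widehat\Sigma$ from the
identity to a map that fixes $D_1\cup D_2$ pointwise. The final map defines
an element of $\Gamma$ fixing $a$, called a \emph{slide}.

\begin{lemma}\label{lem:slide}\
\begin{enumerate}
\item Up to an inner automorphism, a slide acts on $\widehat\pi*\Span b$ by
fixing $\widehat\pi$ and sending $b$ to $w_1bw_2$, for some
$w_1,w_2\in\widehat\pi$. Every pair $(w_1,w_2)$ occurs.
\item Every curve dual to $a$ is the image of $b$ under a slide.
\end{enumerate}
\end{lemma}

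\begin{proof}
A curve dual to $a$ is given by an arc in $\widehat\Sigma$ joining $D_1$ to
$D_2$, with prescribed endpoints. The final map of the isotopy is inner on
$\widehat\pi$. Up to homotopy in $\widehat\Sigma$, it prolongs the arc of $b$
at its ends by the tracks of the two discs. Either disc can be pushed round
any loop that avoids the other, and (1) follows.

The two discs and a thin band along an arc form a larger disc. Two
orientation-preserving embeddings of a disc in $\widehat\Sigma$ are ambient
isotopic. Applying this to two embeddings that agree on $D_1\cup D_2$, we
get (2).
\end{proof}

\section{Redundant orbits}\label{sec:main}

\begin{definition}
A pair $(\rho,a)$ is \emph{redundant} if $\rho(a)=1$ and
$\widehat\rho(\widehat\pi)=G$. The orbit of $[\rho]$ under $\Gamma$ is then
called \emph{redundant}.
\end{definition}

In standard generators $a_1,b_1,\dots,a_g,b_g,\dots$ of $\pi$, an orbit is
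redundant when one of its members kills $a_1$ and remains surjective after
$b_1$ is omitted. Nothing is assumed about the monodromy at the punctures,
or about lifting to $\SL(2,p)$.

Redundant orbits exist for every $p$, unless $(g,n)=(2,0)$, in which case
$\widehat\pi$ is abelian. For the closed surface of genus two we call an
orbit \emph{standard} if one of its members kills $a_1,a_2$ and sends
$b_1,b_2$ to non-commuting elements of order $p$.

\begin{theo}\label{thm:main}
Let $\Sigma$ have genus $g\ge2$ and $n\ge0$ punctures, let $p\ge5$ be a
prime, and let $O$ be an orbit of the pure mapping class group $\Gamma$ on
the $\PSL(2,p)$-covers of $\Sigma$. Assume that
\begin{enumerate}
\item $O$ is redundant, or
\item $(g,n)=(2,0)$ and $O$ is standard.
\end{enumerate}
Then the group induced by $\Gamma$ on $O$ is $\Alt(O)$ or $\Sym(O)$. If
$g\ge3$, it is $\Alt(O)$.
\end{theo}

We shall see in Lemma~\ref{lem:cycles} that a twist acts on $O$ with order
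$p(p^2-1)/4$, and that $|O|\ge p$. Thus, for a fixed surface, infinitely
many different groups arise.

For the first consequence we need a topological lemma. For closed surfaces
it is a known fact about compression bodies~\cite{BV}.

\begin{lemma}\label{lem:curve}
A curve $c\ne a$ has nontrivial image in $\widehat\pi*\Span b$.
\end{lemma}

\begin{proof}
Suppose that the image is trivial, and put $c$ in minimal position with
$a$. If the two are disjoint, then $c$ bounds a disc in $\widehat\Sigma$.
If this disc contains exactly one $D_i$, then $c=a$, and otherwise $c$
separates $\Sigma$. Both are excluded.

So $a$ cuts $c$ into arcs, which spell a cyclic word
$w_1b^{\pm1}w_2b^{\pm1}\cdots$ with $w_i\in\widehat\pi$. By the normal form
theorem for free products, one of the arcs has both ends on the same disc,
say $D_1$, and represents $1\in\widehat\pi$. Together with an arc of
$\partial D_1$ it bounds a disc $\Delta$ in
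$\widehat\Sigma\setminus\operatorname{int}D_1$. There are no bigons, so
$\Delta$ contains $D_2$.

An arc of $c$ with an end on $D_2$ lies in the annulus
$\Delta\setminus\operatorname{int}D_2$. Its other end is on $D_1$, again
because there are no bigons. Hence $\partial D_1$ carries at least two more
endpoints than $\partial D_2$. But each carries exactly $|a\cap c|$.
\end{proof}

\begin{cor}\label{cor:res}
For $g\ge3$ and $n\ge0$, the group $\Gamma$ is residually alternating: every
$\varphi\ne1$ has nontrivial image under some epimorphism from $\Gamma$ onto
a finite alternating group.
\end{cor}

\begin{proof}
Since $\varphi$ is not central, there is a curve $a$ with
$c=\varphi(a)\ne a$. By Lemma~\ref{lem:curve}, $c$ is nontrivial in
$\widehat\pi*\Span b$.

The group $\widehat\pi$ is a nonabelian free group or surface group, so it
is fully residually free~\cite{Bau}. We can therefore map it onto a
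nonabelian free group $F$ without killing any syllable of $c$. Then $c$
survives in the free group $F*\Span b$, which we embed in $\PSL(2,\Z)$.

Reduce modulo a large prime $p$. The element $c$ still survives. Moreover
$F$ maps onto $G$, because by Lemma~\ref{lem:G}(4) all proper subgroups of
$G$ satisfy the law $[[x_1,x_2],[x_3,x_4]]^{60}=1$, which fails in $F$. We
obtain a redundant pair $(\rho,a)$ with $\rho(\varphi(a))\ne1$. So $\varphi$
moves $[\rho]$, and Theorem~\ref{thm:main} applies to the orbit of $[\rho]$.
\end{proof}

\begin{cor}\label{cor:char}
Let $\pi_g$ be the fundamental group of the closed orientable surface of
genus $g\ge2$. For infinitely many $m$ there is a characteristic subgroup
$N$ of $\pi_g$ with $\pi_g/N\cong\Alt(m)$.
\end{cor}

\begin{proof}
Take $n=1$. The extended mapping class group of $\Sigma$ is $\Aut(\pi_g)$,
and contains $\Gamma$ with index two. The inner automorphisms form the
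point-pushing subgroup, which is isomorphic to $\pi_g$. It is generated by
the elements $T_cT_{c'}^{-1}$, where the curves $c,c'$ bound an annulus
containing the puncture~\cite[Chapters 4 and 8]{FM}.

Let $\rho$ kill the first $g-1$ handles and send $a_g,b_g$ to
$u=\mat1101$ and $v=\mat1011$. The pair $(\rho,a_1)$ is redundant. Let $O$
be the orbit of $[\rho]$.

Collapsing the first $g-1$ handles to a point gives a punctured torus, and
$\rho$ factors through its fundamental group. Take a reflection of this
torus that exchanges $a_g$ and $b_g$, with the point and the puncture on its
mirror. It comes from a reflection of $\Sigma$. That reflection fixes
$[\rho]$, since $\mat0110$ interchanges $u$ and $v$ by conjugation. So all
of $\Aut(\pi_g)$ acts on $O$, and the kernel $N$ of the action of $\pi_g$ is
characteristic.

As twists are conjugate, $\pi_g$ acts by even permutations. Let $c'$ be a
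curve dual to $b_1$ which, together with $a_1$, bounds an annulus containing
the puncture. Then $\rho(c')$ is conjugate to $[u,v]^{\pm1}\ne1$. Hence
$[\rho]T_{c'}$ does not kill $b_1$, while $[\rho]T_{a_1}=[\rho]$ does. So
$\pi_g$ acts nontrivially. By Theorem~\ref{thm:main} its image is a
nontrivial normal subgroup of $\Alt(O)$, and so it is $\Alt(O)$. Now let $p$
vary.
\end{proof}

Finally, let $\Sigma$ be the boundary of a handlebody of genus $g\ge3$, and
let $M_\varphi$ be obtained by gluing two copies of the handlebody along
$\varphi\in\Gamma$. Fix a finite generating set of $\Gamma$ containing $1$.
Following~\cite{DT}, take for $\varphi$ a product of $L$ independent,
uniformly chosen generators. Let $c_p$ be the number of regular
$\PSL(2,p)$-covers of $M_\varphi$.

\begin{cor}\label{cor:heegaard}
Fix $g\ge3$. For any finite set of primes $p\ge5$, the variables $c_p$
converge jointly in law, as $L\to\infty$, to independent hypergeometric
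variables. The limiting probability that $c_p>0$ is at least
$1-e^{-1}-o(1)$ as $p\to\infty$.
\end{cor}

\begin{proof}
Let $E\subseteq X$ consist of the classes that factor through the
fundamental group $F_g$ of the handlebody, so that
$c_p=|E\varphi\cap E|$. The group $\Out(F_g)$ is transitive on
$E$~\cite{Gil}, and each of its elements is induced by an element of
$\Gamma$ that extends to the handlebody~\cite{Gri}. So $E$ lies in one orbit
$O_p$. This orbit is redundant, as $G$ is $2$-generated.

The simple quotients $\Alt(O_p)$ of $\Gamma$ have distinct kernels, because
a twist has a different order in each. Hence $\Gamma$ maps onto any finite
product of them. In the limit the sets $E\varphi$ are therefore independent,
and each is a uniform subset of $O_p$ of size $|E|$. This proves the first
claim, and bounds the probability of $c_p=0$ by $\exp(-|E|^2/|O_p|)$.

Almost all pairs generate $G$ as $p\to\infty$, and $|\Aut(G)|=2|G|$. So
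$|E|\sim|G|^{g-1}/2$. By Frobenius's formula, the number of homomorphisms
$\pi\to\SL(2,p)$ is
\[
(2|G|)^{2g-1}\sum_\chi\chi(1)^{2-2g}\sim(2|G|)^{2g-1},
\]
since $\SL(2,p)$ has $p+3$ nontrivial irreducible characters, each of degree
at least $(p-1)/2$. A class in $O_p$ consists of $2|G|$ epimorphisms. Each
lifts to $\SL(2,p)$, as those in $E$ do, and it does so in $2^{2g}$ ways.
Thus $|O_p|\le(1+o(1))|G|^{2g-2}/4$, and $|E|^2/|O_p|\ge1-o(1)$.
\end{proof}

The value $1-e^{-1}$ is the limit found in~\cite{DT} in the opposite regime,
where $p$ is fixed and $g\to\infty$.

\begin{remark}
We do not determine the orbits of $\Gamma$ on $X$, which is why
Corollary~\ref{cor:heegaard} gives only a lower bound for the probability.
Nor do we treat simple groups other than $\PSL(2,p)$. In the proof of
primitivity for redundant orbits, the obstacle to doing so is
Lemma~\ref{lem:handle}.
\end{remark}

\section{Primitivity}\label{sec:prim}

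Let $O$ be as in Theorem~\ref{thm:main}. We fix a $\Gamma$-invariant
partition of $O$ into more than one block, and aim to show that some block,
and hence every block, is a single point. Write $\Gamma_B$ for the setwise
stabiliser of a block $B$. Since $\Gamma$ is transitive on $O$, we have
$\Gamma_B\ne\Gamma$.

An element that fixes a point of $B$ lies in $\Gamma_B$. So \eqref{eq:fix}
gives the following.

\begin{lemma}\label{lem:coprime}
If $B$ contains classes $[\rho],[\rho']$ such that $\rho(c)$ and $\rho'(c)$
have coprime orders, then $T_c\in\Gamma_B$. In particular this holds if some
member of $B$ kills $c$.
\end{lemma}

\begin{lemma}\label{lem:star}
There is no curve $a$ such that $\Gamma_B$ contains $T_a$ and all the $T_d$
with $d$ dual to $a$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma~\ref{lem:Gamma}(3), the $\Gamma_B$-orbit of $a$ contains
all curves dual to $a$. Being an orbit, it then contains all curves dual to
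any of its members. By Lemma~\ref{lem:Gamma}(2) it contains every curve. So
$\Gamma_B$ contains all twists, and $\Gamma_B=\Gamma$.
\end{proof}

The next lemma compares two members of a block inside one handle.

\begin{lemma}\label{lem:handle}
Let $(a,b)$ be a handle, and let $[\rho]\in B$, where $\rho(a)=1$ and
$u=\rho(b)$ has order $p$. Then one of the following holds.
\begin{enumerate}
\item $B$ contains $[\rho_{u^j}]$ for all $j\in\F_p\setminus\{0\}$, and
$T_b\in\Gamma_B$.
\item For every $[\rho']\in B$ we have $\rho'(a)=1$, and $\rho'(b)$ has
order $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the curves $b$ and $ab^t$, for $1\le t\le p-1$. Their images under
$\rho$ all have order $p$.

Suppose first that for one of these curves $c$, and for some
$[\rho']\in B$, the order of $\rho'(c)$ is prime to $p$. By
Lemma~\ref{lem:coprime}, both $T_c$ and $T_a$ lie in $\Gamma_B$. Consider
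the homomorphisms that agree with $\rho$ on $\pi'$ and send $a,b$ to
$u^i,u^j$. They form a plane $\F_p^2$, on which the mapping classes
supported in the handle act linearly, through the homology of the handle.
The twist along a curve of the handle acts as a transvection, whose fixed
line consists of the homomorphisms killing that curve.

As $\rho(a)=1\ne\rho(c)$, the fixed lines of $T_a$ and $T_c$ are different.
So these two twists generate $\SL(2,p)$ on the plane, and $B$ contains the
class of every nonzero vector. Among these vectors are all the $\rho_{u^j}$
with $j\ne0$, and also one that kills $b$. This gives (1).

In the remaining case take any $[\rho']\in B$, and put $x=\rho'(a)$ and
$u'=\rho'(b)$. By Lemma~\ref{lem:G}(1), the elements $u'$ and $xu'^t$, for
$t\ne0$, all have order $p$. We may assume that $u'=\mat1101$. The affine
function \eqref{eq:trace} takes values in $\{2,-2\}$ at $p-1\ge4$ points, so
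it is constant. Thus $x$ is upper triangular of trace $\pm2$, that is,
$x=u'^s$ for some $s\in\F_p$. If $s\ne0$, then $t=-s$ gives $xu'^t=1$, which
does not have order $p$. So $x=1$, and (2) holds.
\end{proof}

\subsection{The redundant case}

Here the slides play the part of the translations in~\cite{ACS}.

\begin{lemma}\label{lem:cosets}
Let $(\rho,a)$ be redundant, with $[\rho]\in O$, and let $b$ be dual to $a$.
The classes $[\rho_y]$, for $y\in G$, belong to $O$ and lie in pairwise
different blocks.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:slide}(1), a slide sends each $[\rho_y]$ to
$[\rho_{g_1yg_2}]$, where $g_i=\widehat\rho(w_i)$. Since $\widehat\rho$ is
onto, all pairs $(g_1,g_2)\in G\times G$ occur. Hence all the $[\rho_y]$ lie
in $O$, and the blocks induce a partition of $G$ that is invariant under
left and right translations. Such a partition consists of the cosets of a
normal subgroup. As $G$ is simple, it suffices to exclude that one block $B$
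contains all the $[\rho_y]$.

Suppose it does, and let $d$ be dual to $a$. By Lemma~\ref{lem:slide} there
are $g_1,g_2\in G$ such that $\rho_y(d)$ is conjugate to $g_1yg_2$ for all
$y$. This element is trivial for a suitable $y$, so $T_d\in\Gamma_B$ by
Lemma~\ref{lem:coprime}. Also $T_a\in\Gamma_B$. This contradicts
Lemma~\ref{lem:star}.
\end{proof}

\begin{cor}\label{cor:kill}
If $(\rho,a)$ is redundant and $[\rho]\in B$, then every member of $B$ kills
$a$.
\end{cor}

\begin{proof}
Slides fix $a$. After applying one to $B$, we may assume that $\rho(b)$ has
order $p$. Lemma~\ref{lem:cosets} excludes the first alternative of
Lemma~\ref{lem:handle}, so the second one holds.
\end{proof}

Now let $O$ be redundant. By Lemma~\ref{lem:cosets} it contains a class
$[\rho]$ with
\[
\rho(a)=\rho(b)=1,\qquad\rho(\pi')=G .
\]
Let $B$ be its block, and let $[\rho']\in B$. Both $(\rho,a)$ and $(\rho,b)$
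are redundant, so by Corollary~\ref{cor:kill} all members of $B$ kill $a$
and $b$.

Take $w\in\ker\widehat\rho$, and a slide $\sigma$ that sends $b$ to $bw$. It
fixes $[\rho]$, so $[\rho']\sigma\in B$. Hence $[\rho']\sigma$ kills $b$,
which says that $\widehat{\rho'}(w)=1$. It follows that
$\ker\rho\le\ker\rho'$. Both homomorphisms are onto $G$, so
$[\rho']=[\rho]$. Thus $B$ is a single point.

\subsection{The closed surface of genus two}

Write $\Sigma=\partial(P\times[0,1])$, where $P$ is a pair of pants. The
boundary circles of $P$ give three disjoint curves $b_1,b_2,b_3$ on
$\Sigma$. Three disjoint arcs of $P$, joining the boundary circles in pairs,
give three disjoint curves $m_{12},m_{13},m_{23}$, which bound discs in
$P\times[0,1]$. The curve $m_{ij}$ is dual to $b_i$ and $b_j$, and is
disjoint from the third. So
\begin{equation}\label{eq:chain}
m_{12},\quad b_1,\quad m_{13},\quad b_3,\quad m_{23}
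\end{equation}
is a chain of five curves.

We take as the two handles $(a_1,b_1)=(m_{13},b_1)$ and
$(a_2,b_2)=(m_{23},b_2)$. A homomorphism that kills $a_1$ and $a_2$ factors
through $\pi_1(P)$, which is free on $b_1,b_2$, with $b_3=(b_1b_2)^{-1}$.
We write $\rho_{x,y}$ for the one that sends $b_1,b_2$ to $x,y$.

\begin{lemma}\label{lem:two}
Let $[\rho_{u,v}]\in B$, where $u$ has order $p$. Then the second
alternative of Lemma~\ref{lem:handle} holds for the handle $(a_1,b_1)$.
\end{lemma}

\begin{proof}
Otherwise $T_{b_1}\in\Gamma_B$, and $B$ contains $[\rho_{u^j,v}]$ for all
$j\ne0$. Since $\Span{u,v}=G$, formula \eqref{eq:trace} shows that the
traces of the elements $u^jv$, for $j\ne0$, take all values but one. In
particular they include one of $\pm1$ and one of $\pm2$. So the image of
$b_3$ has order $3$ for one member of $B$, and order $p$ for another. By
Lemma~\ref{lem:coprime}, $T_{b_3}\in\Gamma_B$.

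The curves $m_{ij}$ are killed by $\rho_{u,v}$, so their twists lie in
$\Gamma_B$ as well. Thus $\Gamma_B$ contains the twists along the chain
\eqref{eq:chain}, and $\Gamma_B=\Gamma$, a contradiction.
\end{proof}

Let $O$ be standard. It contains a class $[\rho_{u,v}]$ with $u,v$ of order
$p$. Let $[\rho']$ be in the same block. By Lemma~\ref{lem:two}, applied to
each of the two handles, $\rho'=\rho_{u',v'}$ with $u',v'$ of order $p$.
Each of the two pairs generates $G$, so after applying automorphisms of $G$
we may assume that
\[
u=u'=\mat1101,\qquad v=\mat10\lambda1,\qquad v'=\mat10{\lambda'}1,
\qquad\lambda\lambda'\ne0 .
\]
Choose $k$ with $k\lambda=-4$, and apply a slide that sends $b_1$ to
$b_1b_2^k$. We find that $[\rho_{uv^k,v}]$ and $[\rho_{uv'^k,v'}]$ lie in
one block. The element $uv^k$ has trace $2+k\lambda=-2$, so it has order
$p$. By Lemma~\ref{lem:two}, so does $uv'^k$, whence $2+k\lambda'=\pm2$. As
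$k\lambda'\ne0$, we get $\lambda'=\lambda$. So the block is a single point
in this case too.

\section{O'Nan-Scott}\label{sec:ons}

Let $Q$ be the permutation group induced by $\Gamma$ on $O$. By
Section~\ref{sec:prim} it is primitive. We have no regular abelian subgroup
at our disposal, as there is in~\cite{ACS}, but we do have elements of small
support. The appropriate consequence of the O'Nan-Scott theorem and of the
classification of finite simple groups is due to Liebeck and Saxl.

\begin{theo}[{\cite[Theorem 2]{LS}}]\label{thm:LS}
Let $Q$ be a primitive group of degree $N$, in which some nontrivial element
moves fewer than $N/3$ points. Then there are $m\ge5$, $1\le k\le m/2$ and
$r\ge1$ such that
\[
\Alt(m)^r\le Q\le\Sym(m)\wr\Sym(r),
\]
in the product action on $\Delta^r$, where $\Delta$ is the set of
$k$-element subsets of $\{1,\dots,m\}$.
\end{theo}

\begin{lemma}\label{lem:cycles}
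The permutation of $O$ induced by a twist has a fixed point. It is a product
$t_1t_2t_3$ of elements of $Q$ with pairwise disjoint supports, whose orders
are $p$, $(p-1)/2$ and $(p+1)/2$.
\end{lemma}

\begin{proof}
Call these three numbers $n_1,n_2,n_3$. There is a handle $(a,b)$ such that,
for each $i$, the orbit $O$ contains a class $[\rho]$ with $\rho(a)=1$ and
$\rho(b)$ of order $n_i$. In the redundant case this follows from
Lemma~\ref{lem:slide}(1). In the standard case we use the classes
$[\rho_{uv^k,v}]$, for which the trace $2+k\lambda$ of $uv^k\ne1$ is
arbitrary.

Such a class is fixed by $T_a$, and all twists are conjugate, so every twist
has a fixed point. The homomorphism $\rho\circ(T_b^j)_*$ sends $a$ to
$\rho(b)^{\pm j}$. Together with \eqref{eq:fix}, this shows that the cycle
of $T_b$ through $[\rho]$ has length exactly $n_i$.

By \eqref{eq:fix} and Lemma~\ref{lem:G}(1), the length of every cycle of
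$T_b$ divides some $n_i$. Let $t_i$ be the product of the cycles whose
length divides $n_i$. It has order $n_i$. It is induced by a power of $T_b$,
because the $n_i$ are pairwise coprime.
\end{proof}

The three supports are nonempty and disjoint, and they do not cover $O$. So
one of them has fewer than $|O|/3$ points, and Theorem~\ref{thm:LS} applies.
It remains to prove that $r=k=1$.

\subsection{The wreath product case}

Suppose $r>1$. An element outside the base group $\Sym(m)^r$ fixes at most
$|\Delta|^{r-1}$ points, since one coordinate of a fixed point is determined
by another. On the other hand, every nontrivial element of the wreath
product moves at least $2|\Delta|^{r-1}$ points.

Each $t_i$ fixes the supports of the other two, so it lies in the base
group. Hence every twist acts as an element of the base group, and so does
all of $Q$. The fibres of a coordinate projection are then nontrivial blocks
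for $Q$, which contradicts primitivity.

\subsection{The almost simple case}

We now have $r=1$, so that $O=\Delta$ and $Q\le\Sym(m)$. Suppose $k\ge2$,
and note that $k\le m-2$. Choose letters $i,j$ with $it_1\ne i$ and
$jt_2\ne j$. A subset that contains exactly one letter from each of the
pairs $\{i,it_1\}$ and $\{j,jt_2\}$ is moved by both $t_1$ and $t_2$.

There is such a subset of size $k$. If the pairs are disjoint, take one
letter from each, and $k-2$ of the other $m-4$ letters. If they meet, take a
common letter, and $k-1$ of the at least $m-3$ letters outside both. This
contradicts the disjointness of the supports of $t_1$ and $t_2$.

So $k=1$, and $Q$ is $\Alt(O)$ or $\Sym(O)$. When $g\ge3$ the group $\Gamma$
is perfect, and so $Q=\Alt(O)$. This completes the proof of
Theorem~\ref{thm:main}.

\end{document}
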